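\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,url}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\m}{\mathfrak m}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\title[A nonlinear Hukuhara--Turrittin theorem]{Local Uniformization of Foliations to Integrable Form: a Nonlinear Hukuhara--Turrittin Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}
We prove that a formal vector field in any number of variables can be solved in closed form after finitely many local blow-ups and ramifications. The same is true for foliations of any rank. This is a Local Uniformization theorem whose final forms are the nonlinear counterpart of the Hukuhara--Turrittin normal form of a linear system.

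Let $k$ be an algebraically closed field of characteristic zero, let $R=k[[z_1,\ldots,z_n]]$ and let $K$ be its fraction field. Fix a valuation $\nu$ of $K$ that dominates $R$ and has residue field $k$. Its rank is arbitrary.

\begin{theorem}[Local Uniformization to integrable form]\label{t1}
Let $\xi\neq0$ be a formal vector field. There are a finite sequence of local transformations $R\to R'$ along $\nu$, logarithmic coordinates $Y_1,\ldots,Y_n$ of $R'$ and an index $p$ with the following properties.
\begin{enumerate}
\item $\xi$ is a Laurent monomial times a logarithmic vector field that has a unit among its logarithmic coefficients.
\item The functions $Y_1,\ldots,Y_{p-1}$ and
$$Y_i-g_i-\lambda_iY_p,\qquad p<i\le n,$$
are first integrals of $\xi$. Here $g_i,\lambda_i\in R'[1/E]$ depend only on $Y_1,\ldots,Y_{i-1}$, and the $\lambda_i$ are themselves first integrals.
\end{enumerate}
\end{theorem}

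The terms have the following meaning. A \emph{local transformation} consists in extracting a root of a coordinate, blowing up non-singular formal centers of codimension two, and completing. The sequence is \emph{along $\nu$} if $\nu$ extends to a valuation dominating $R'$. The ring $R'$ carries a normal crossings divisor $E=\{s_1\cdots s_e=0\}$, and a \emph{Laurent monomial} is a unit times $s^\alpha$, $\alpha\in\ZZ^e$. We call $Y_1,\ldots,Y_n$ \emph{logarithmic coordinates} if each $Y_i$ lies in the maximal ideal or is the logarithm of a Laurent monomial, and the $dY_i$ are a basis of the forms with logarithmic poles along $E$. A function \emph{depends only on} $Y_1,\ldots,Y_i$ if its differential is a combination of $dY_1,\ldots,dY_i$.

The integral curves of $\xi$ are thus given, one variable after another, by $Y_i=g_i+\lambda_iY_p+C_i$. This should be compared with the solutions $y_i=C_it^{\lambda_i}\exp g_i(t)$ of a diagonal linear system. In the nonlinear case each exponential may enter the exponents of the following ones.

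A \emph{foliation} of rank $r$ is an $r$-dimensional $K$-space $\cF$ of vector fields closed under brackets. We say that it is in \emph{integrable form} if there are logarithmic coordinates and a set $J$ of $r$ indices such that, for each $i\notin J$, there is a first integral
$$H_i=Y_i-g_i-\sum_{j\in J,\ j<i}\lambda_{ij}Y_j,$$
where $g_i$ and $\lambda_{ij}$ have poles only along $E$ and depend only on $Y_1,\ldots,Y_{i-1}$, and the $\lambda_{ij}$ are first integrals. The $n-r$ functions $H_i$ are clearly independent.

\begin{theorem}\label{t2}
A formal foliation of any rank takes integrable form after a finite sequence of local transformations along $\nu$.
\end{theorem}

For $n=2$ these statements follow from Seidenberg's theorem \cite{Sei} and the classical formal normal forms. For $n\geq3$ the goal has been to make the linear part non-trivial. In dimension three, Cano \cite{Can1} and Cano, Roche and Spivakovsky \cite{CRS} reach log-elementary singularities. Panazzolo \cite{Pan} and McQuillan and Panazzolo \cite{MP} reach \emph{elementary} ones, with non-nilpotent linear part. The reduction of algebraic line foliations to elementary singularities has recently been obtained in all dimensions: see Guo, Hou and Xie \cite[Appendix C]{GHX}, and a related theorem in \cite{Res}. An elementary singularity can still be far from integrable, since the vector field on its center manifold is arbitrary.

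Integrable final forms were known for linear equations \cite{Tur}, for flat connections (Kedlaya \cite{Ked}, Mochizuki \cite{Moc}), and for codimension one foliations in dimension three \cite{Can2}. For higher dimension or rank see also \cite{CF,BS}. We know of no earlier form of Theorem \ref{t1}, even for $n=3$.

Our centers are formal, as in \cite{Can1}. For algebraic foliations we deduce a birational statement, with no ramification. It is an alternative of the same kind as \cite[Theorem 3]{CRS}.

\begin{theorem}\label{t3}
Let $\cF$ be a foliation of rank $r$ on an $n$-dimensional projective variety $M_0$, and let $\nu$ be a real valuation of $k(M_0)$ with residue field $k$. There is a composition $M\to M_0$ of blow-ups with non-singular centers, with $M$ non-singular, such that one of the following holds at the center $P$ of $\nu$.
\begin{enumerate}
\item For some regular system of parameters $z$, the foliation has $n-r$ independent first integrals $g+\sum_j\lambda_j\log z_j$, with $g,\lambda_j\in\widehat\cO_{M,P}[1/z_1\cdots z_n]$.
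\item Some non-zero $\hat f\in\widehat\cO_{M,P}$ has infinite value, that is, it is a limit of elements $f_i\in\cO_{M,P}$ with $\nu(f_i)\to\infty$.
\end{enumerate}
\end{theorem}

We make no claim about algebraic centers in case (2). Our results are local, and complete integrability cannot be achieved on a single birational model.

\begin{theorem}\label{t4}
Consider $\xi=x\partial_x+zy\partial_y+y(1-x)^{-1}\partial_z$. For any birational morphism $M\to\mathbb P^3$, with $M$ projective and non-singular, property (1) of Theorem \ref{t3} fails at infinitely many points of $M$.
\end{theorem}

The plan of the proof goes back to Bruno \cite{Bru}: the semisimple part of an elementary vector field generates a torus of symmetries, and the quotient has smaller dimension. The quotient is only formal. So the induction needs a reduction to elementary singularities for arbitrary formal vector fields, compatible with a divisor, and we cannot quote the algebraic theorem.

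We prove this reduction in Part 1, for weighted families of vector fields and functions. We use weighted and logarithmic blow-ups as in \cite{ATW1,ATW2,McQ}, and the privileged coordinates of sub-Riemannian geometry \cite{Bel,LM}. The main point is a substitute for maximal contact: when no contact hypersurface is available, a suitable sum of Lie brackets has a center manifold that plays its role. In Part 2 we carry out the induction and prove Theorems \ref{t1} and \ref{t2}. Part 3 contains the proofs of Theorems \ref{t3} and \ref{t4}.

\part{Reduction of weighted systems}

\section{Formal local models}\label{s1}
A \emph{model} is a power series ring $(R,\m)$ in $n$ variables with a normal crossings divisor $E$, possibly empty. Its \emph{coordinates} are the regular systems of parameters $z=(s_1,\ldots,s_e,x_1,\ldots,x_m)$ with $E=\{s_1\cdots s_e=0\}$. We write $D$ for the free module with basis $s_j\partial/\partial s_j$, $\partial/\partial x_i$, and $\Omega$ for its dual. An element of $D$ or of $R$ \emph{vanishes} if it lies in $\m D$ or in $\m$. Thus $s_1\partial/\partial s_1$ does not vanish. A \emph{monomial} is a unit times $s^\alpha$, $\alpha\in\NN^e$, and $\theta(\log f)$ means $\theta(f)/f$.

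\subsection{Filtrations and special coordinates}
Coordinates $z$ and weights $w\in\QQ^n_{\geq0}$ define a \emph{filtration} $F$, where $F^a$ is the ideal generated by the $z^\alpha$ with $\langle w,\alpha\rangle\geq a$. We call $z$ \emph{adapted} to $F$. A function has weight $\geq a$ if it lies in $F^a$. A vector field $\theta\in D$ has weight $\geq a$ if $\theta F^b\subset F^{a+b}$ for all $b$. Equivalently, $\theta(\log s_j)\in F^a$ and $\theta(x_i)\in F^{a+w(x_i)}$.

\begin{lemma}\label{same}
If $\tilde z$ are coordinates with $\tilde z_i\in F^{w_i}$ for all $i$, then $(\tilde z,w)$ also defines $F$.
\end{lemma}
\begin{proof}
The automorphism $z\mapsto\tilde z$ maps $F^a$ into itself. It maps it onto itself because $R$ is noetherian.
\end{proof}

Let $h\in D$ satisfy $h(\m)\subset\m$. The generalized eigenspaces of $h$ on the quotients $R/\m^l$ give a decomposition of $R$ into closed subspaces $R_\lambda$, with $R_\lambda R_{\lambda'}\subset R_{\lambda+\lambda'}$. The operator $h$ is bijective on the closed span of the $R_\lambda$, $\lambda\neq0$. The same holds for finitely generated modules of functions or forms stable under the Lie derivative, compatibly with inclusions.

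\begin{lemma}\label{eigen}
If $h(\m)\subset\m$ and $h$ has weight $\geq0$ for $F$, then $F$ has adapted coordinates with $z_i\in R_{\lambda_i}$. If $h$ vanishes, then $s_j\in R_0$.
\end{lemma}
\begin{proof}
The ideal $(s_j)$ is stable, so it has a generator in $R_\lambda$, where $\lambda=h(\log s_j)(0)$. The filtration induces a stable flag in $\m/\m^2$. In each graded piece, complete the classes of the $s_j$ of that weight to a basis of generalized eigenvectors. Lift these to the spaces $F^a\cap\m\cap R_\lambda$ and apply Lemma \ref{same}.
\end{proof}

Let $Z=\{t_1=\cdots=t_r=0\}$, where the $t_i$ are some of the $x_i$. It is again a model. Let $\theta_1,\ldots,\theta_r\in D$ be \emph{transversal} to $Z$, that is, let $\det(\theta_it_j)$ be a unit. Put $\theta^\alpha=\theta_r^{\alpha_r}\cdots\theta_1^{\alpha_1}$. The map
\begin{equation}\label{exp}
f\longmapsto\sum_\alpha\frac{\tau^\alpha}{\alpha!}\,(\theta^\alpha f)|_Z
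\end{equation}
is a ring isomorphism $R\simeq\cO_Z[[\tau_1,\ldots,\tau_r]]$ respecting $E$. Among the isomorphisms that induce the identity on $Z$, it is characterized by
\begin{equation}\label{char}
(\theta_i-\partial/\partial\tau_i)(R)\subset(\tau_1,\ldots,\tau_{i-1}),\qquad i=1,\ldots,r.
\end{equation}

\subsection{Local transformations}
We use a game between two players, as in \cite{Can1}. Player A chooses coordinates $z$ and weights $0\neq w\in\NN^n$. Player B answers with a point $q\in k^n$, such that $q_i=0$ whenever $w_i=0$, and an index $i_0$ with $q_{i_0}\neq0$. The new model is $R'=k[[\sigma,z'_i;\ i\neq i_0]]$, where
$$z_i=\sigma^{w_i}(q_i+z'_i),\qquad z'_{i_0}=0.$$
Its divisor is given by $\sigma$ and those $s'_j$ for which $q_j=0$. This \emph{local transformation} is a completed chart of a weighted blow-up. It factors as the ramification $z_{i_0}=q_{i_0}\sigma^{w_{i_0}}$ followed by blow-ups with codimension two centers. We say that \emph{A can reach} a situation if A has a strategy that leads to it in finitely many moves, whatever the answers.

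Monomials remain monomials. A direct computation modulo $d\sigma/\sigma$ shows that
\begin{equation}\label{basis}
ds_j/s_j,\quad\sigma^{-w(x_i)}dx_i\quad\text{are a basis of }\Omega'.
\end{equation}
Hence, if $\theta$ in $D$ or $R$ has weight $\geq a\in\ZZ$, then $\sigma^{-a}\theta$ lies in $D'$ or $R'$. We shall also use the following evident property.
\begin{quote}
(U) Let $\varphi:R\to S$ be a local homomorphism to a power series ring. Assume that all the $\varphi(z_i)/\rho^{w_i}$ lie in $S$ for some $\rho\in S$, and that one of them with $w_i>0$ is a unit. Then $\varphi$ factors through $R'$ for a suitable answer, and $\sigma$ maps to a unit times $\rho$.
\end{quote}

Weight one on a single $x_i$ just adds $x_i=0$ to $E$. If only the $s_j$ have positive weights, then $\Omega'=R'\Omega$. This covers ramifications of $E$ and \emph{combinatorial blow-ups}, where two of the $s_j$ have weight one. An ideal generated by monomials can be made principal by blowing up intersections of pairs of components of the divisor \cite{Gow}. So A can achieve this by combinatorial blow-ups.

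Finally, B can follow a valuation $\nu$ with residue field $k$. Choose $i_0$ minimizing $\nu(z_i)/w_i$ among the indices with $w_i>0$, extend $\nu$ to $K(\sigma)$ with $\sigma^{w_{i_0}}=z_{i_0}$, and let $q_i$ be the residue of $z_i/\sigma^{w_i}$. Then $R'$ is the completion of a regular local ring $R^\flat$ dominated by the valuation ring $V$. By flatness, $R'\otimes_{R^\flat}V$ embeds in the fraction field of $R'$. It also maps onto $k$. Its localization at the kernel is dominated by a valuation ring with residue field $k$, which extends $\nu$. It is therefore enough to show that A can reach the conclusions of Theorems \ref{t1} and \ref{t2}.

\subsection{Statements in terms of weighted systems}
\begin{definition}
A \emph{system} $\cS$ consists of a group $\Gamma=\frac1N\ZZ$ and a finite family of pairs $(\theta,a)$, with $\theta\in D$ or $\theta\in R$, and $a\in\Gamma$. We call $a$ the weight of the member $\theta$. The system is \emph{trivial} if all its members of positive weight are zero. A filtration is \emph{$\delta$-admissible} if each member $(\theta,a)$ has weight $\geq\delta a$ for it, and \emph{admissible} if this holds with $\delta=1$. The system is \emph{nilpotent} if it has an admissible filtration.
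\end{definition}

In an \emph{admissible move}, A chooses $\delta\in N\NN$, possibly zero, and a $\delta$-admissible $(z,w)$. The transform $\cS'$ consists of the pairs $(\sigma^{-\delta a}\theta,a)$. After several moves its members are $\tilde\theta=\mu^{-a}\theta$, where $\mu$ is the $N$-th power of a monomial.

\begin{proposition}\label{p1}
For any non-trivial system, A can reach a non-nilpotent transform by admissible moves.
\end{proposition}

Call $\eta\in D$ \emph{elementary} if either $\eta(\m)\not\subset\m$, or $\eta$ is not nilpotent on $\m/\m^2$.

\begin{corollary}\label{cor}
Player A can turn finitely many given elements of $K^*$ into Laurent monomials. Player A can also turn a given $0\neq\xi\in K\otimes D$ into a Laurent monomial times an elementary vector field.
\end{corollary}
\begin{proof}
The system $\{(f,1)\}$ is nilpotent whenever $f\in\m$. Applied to the product of the numerators and denominators, this gives the first assertion. We may then assume $\xi\in D$ and use the system $\{(\xi,1)\}$. If $\xi$ is not elementary, it vanishes, and we can choose $x$ with $\xi(x_i)\in(s,x_{i+1},\ldots,x_m)+\m^2$. Weights $m+i$ on $x_i$ and large weights on $s$ are then admissible.
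\end{proof}

The rest of Part 1 proves Proposition \ref{p1}. We make $D\oplus R$ a Lie algebra by $[\theta,f]=\theta(f)$ and $[f,g]=0$. A \emph{bracket of $\cS$} is an iterated bracket of one or more members, and its weight is the sum of their weights.

The \emph{closure} of $\cS$ is the smallest decreasing family of subgroups $L^a\subset D\oplus R$, $a\in\Gamma$, with the following properties. It contains each member $(\theta,a)$ in $L^a$, and $R\subset L^0$. It is stable under brackets and under products by its functions, the weights being added. Finally $\theta(\log s_j)\in L^a$ for each vector field $\theta\in L^a$. For a $\delta$-admissible filtration, the elements of $L^a$ have weight $\geq\delta a$. In particular, if $\cS$ is nilpotent, they vanish when $a>0$.

For $\theta\in L^a$ and $\theta'\in L^b$ we have
\begin{equation}\label{br}
\mu^{-a-b}[\theta,\theta']=[\tilde\theta,\tilde\theta']+b\,\tilde\theta(\log\mu)\,\tilde\theta'-a\,\tilde\theta'(\log\mu)\,\tilde\theta,
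\end{equation}
where the last term is omitted if $\theta'$ is a function. It follows that $\mu^{-a}L^a\subset L'^a$, where $L'$ is the closure of $\cS'$.

\section{The critical weight}
Put $\bar R=R/(s)$ and let $T$ be its tangent space. Since the $s_j$ can be given large weights, nilpotency depends only on the image of $\cS$ in the Lie algebra $(D\oplus R)\otimes\bar R$.

\subsection{Privileged coordinates}
\begin{lemma}\label{priv}
Assume that the values at the origin of the brackets of $\cS$ span $T$. Then $\cS$ is nilpotent if and only if all its brackets of positive weight vanish. In that case there is an admissible filtration, called \emph{maximal}, such that in any adapted coordinates $w(x_i)\in\Gamma$, and $\partial/\partial x_i\in T$ is the value of a vector field in $L^{-w(x_i)}$.
\end{lemma}
\begin{proof}
The condition is clearly necessary. Assume it, and let $B^a$ be the $k$-span of the brackets in $D$ of weight $\geq a$. Choose successively brackets $\theta_1,\ldots,\theta_m$ with independent values in $T$, each of weight $-u_i$ as large as possible. Then $u_i\geq0$. Every element of $B^a$ is the sum of an element of $B^a$ with zero value in $T$ and of a combination of the $\theta_i$ with $-u_i\geq a$. Take on $\bar R$ the coordinates given by \eqref{exp}, with $Z$ the origin, and give them the weights $u_i$. Let $F$ be this filtration.

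By a \emph{word} of weight $a_1+\cdots+a_l$ we mean a composition of operators from $B^{a_1},\ldots,B^{a_l}$. Permuting its factors changes it by shorter words of the same weight. Decompose each factor as above, move the parts with zero value to the left, and order the others. By induction on the length, for a word $W$ of weight $-b$ the functional $f\mapsto(Wf)(0)$ is a combination of the $f\mapsto(\theta^\alpha f)(0)$ with $\langle u,\alpha\rangle\leq b$. Therefore
$$F^b=\{f\in\bar R;\ (Wf)(0)=0\text{ for all words $W$ of weight}>-b\}.$$

This shows that $\theta F^b\subset F^{a+b}$ for $\theta\in B^a$. If $(g,a)$ is a function in $\cS$, then each such $Wg$ with $b=a$ is a combination of brackets of positive weight, so $g\in F^a$. Finally, a word of positive weight applied to $\log s_j$ gives a function that is zero at the origin: move a factor of positive weight to the left and use induction on the length. Hence $\theta(\log s_j)\in F^a$ for $\theta\in B^a$.

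Thus $F$ is admissible. The last assertion holds because the values of $B^{-a}$ span the annihilator in $T$ of $\bigcup_{b>a}F^b$.
\end{proof}

For a rational $c\geq0$, let $\cS_c$ be obtained by adjoining a basis of $D$ with weight $-c$, and enlarging $\Gamma$ if necessary. Its admissible filtrations are those of $\cS$ for which all $w(x_i)\leq c$.

\begin{lemma}\label{crit}
If $\cS$ is nilpotent, there is a least $c=c(\cS)$ such that $\cS_c$ is nilpotent. There is no infinite sequence of systems, in the same dimension and with the same list of weights, for which $c(\cS)$ is strictly increasing.
\end{lemma}
\begin{proof}
Let $c$ be the infimum. Choose admissible coordinates $x^{(l)}$ of $\bar R$, with weights $u^{(l)}$, such that $u^{(l)}\to u\in\mathbb R^m$ and $\max u_i\leq c$. The sequences of coefficients of the $x^{(l)}$ define formal coordinates over a non-principal ultrapower of $k$. In these coordinates $u$ satisfies the admissibility inequalities. Indeed, a term violating them also violates them for $u^{(l)}$ when $l$ is large, so its coefficient is zero.

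In fixed coordinates, Dickson's lemma reduces admissibility to finitely many linear inequalities with rational coefficients. So the minimum $c'\leq c$ of the largest weight is attained at a rational point. The brackets of $\cS_{c'}$ of positive weight then vanish, and this condition is independent of the base field. By Lemma \ref{priv}, $\cS_{c'}$ is nilpotent, so $c=c'$.

For the second assertion we use Maclagan's theorem \cite{Mac}: every infinite sequence of monomial ideals of $k[x]$ has an infinite non-increasing subsequence. Write each system in optimal coordinates, and attach to each coefficient of each member the ideal generated by the terms $x^\alpha$ that occur in it modulo $(s)$. We find $i<j$ such that the two systems have the same shape and each ideal of the $j$-th is contained in the corresponding ideal of the $i$-th. The optimal weights of the $i$-th system are then admissible for the $j$-th.
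\end{proof}

\subsection{What happens at the critical weight}
A \emph{contact pair} of weight $b\geq0$ consists of a vector field $\theta\in L^{-b}$ and a function $g\in L^b\cap\m$ such that $\theta(g)$ is a unit.

\begin{lemma}\label{pair}
Let $\cS$ be nilpotent, and let $\theta\in L^a$ and $\theta'\in L^{-a}$ be vector fields or functions. If $[\theta,\theta']$ does not vanish, there is a contact pair.
\end{lemma}
\begin{proof}
Up to exchanging $\theta$ and $\theta'$, the function $\theta(g)$ is a unit, where $g\in L^{-a}$ is one of $\theta'$, $\theta'(x_i)$, $\theta'(\log s_j)$. Since $\theta$ does not vanish, $a\leq0$. If $a<0$, then $g\in\m$. If $a=0$, subtract $g(0)$.
\end{proof}

\begin{lemma}\label{wit}
Let $\cS$ be nilpotent with $c=c(\cS)>0$, and let $L$ be the closure of $\cS_c$. Either $\cS_c$ has a contact pair, or there is a vanishing elementary vector field of the form
\begin{equation}\label{h}
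h=\sum_\iota[\theta_\iota,\theta'_\iota],\qquad\theta_\iota\in L^{a_\iota}\cap D,\quad\theta'_\iota\in L^{-a_\iota}\cap D.
\end{equation}
\end{lemma}
\begin{proof}
We assume that neither holds and show that $c$ can be lowered. Take a maximal filtration for $\cS_c$. The weights $u_i\leq c$ of the $x_i$ are positive, since otherwise there would be a contact pair of weight zero.

These weights grade the polynomial part of $(D\oplus R)\otimes\bar R$. We get a Lie algebra $\mathfrak D=\bigoplus\mathfrak D_d$ with finite-dimensional pieces, where $d\in\Gamma$ and $d\geq-c$. The \emph{initial form} of a member or a bracket of weight $a$ is its component in $\mathfrak D_a$. Call the adjoined members \emph{new}. Let $\mathfrak L$ be the Lie algebra generated by the initial forms of all members, and $\mathfrak J$ its ideal generated by those of the new ones.

A bracket of weight zero containing a new member has length at least two, so it vanishes by Lemma \ref{pair}. A linear combination of such vector fields has the form \eqref{h}, so it has nilpotent linear part. Hence $\mathfrak J_0$ consists of derivations of $k[x]$ of degree zero with nilpotent linear part. These act nilpotently on each $\mathfrak D_d$.

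\emph{Step 1: traces.} Let $\mathfrak A$ be the two-sided ideal generated by $\mathfrak J$ in the enveloping algebra of $\mathfrak L$. We claim that $\mathfrak A_0$ acts on each $\mathfrak D_d$ with trace zero, and argue by induction on $d$.

By reordering, $\mathfrak A_0$ is spanned by products of homogeneous elements of $\mathfrak L$, one of them in $\mathfrak J$, with degrees decreasing from left to right. If all the degrees are zero, the trace is zero, because $\mathfrak J_0$ kills the composition factors of the $\mathfrak L_0$-module $\mathfrak D_d$ by Engel's theorem. Otherwise the product is $PQ$, with $Q$ of degree $-l<0$. Its trace equals that of $QP\in\mathfrak A_0$ on $\mathfrak D_{d-l}$, which is zero.

Let $\kappa\geq0$ bound the weights of the members. The maps $\mathfrak D_d\to\mathfrak D_{d'}$ induced by $\mathfrak A$, for $d,d'\leq\kappa$, span an associative algebra of traceless endomorphisms of $\bigoplus_{d\leq\kappa}\mathfrak D_d$. It is therefore nilpotent: for some $M$, any product of $M$ of them is zero.

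\emph{Step 2: long brackets.} Call a bracket \emph{low} if it and all its sub-brackets have weight $\leq\kappa$. Consider a low bracket with at least $2^M$ occurrences of new members. Descend its binary tree, always choosing a branch with the larger number of new members. At least $M$ of the discarded branches contain a new member, so their initial forms lie in $\mathfrak J$. By Step 1, the initial form of the bracket is zero.

Next, every bracket of weight $\leq0$ is a combination of low brackets in the same members. To see this, work in the free Lie algebra on the members. Let $P_-$ be the span of the low brackets of weight $\leq0$, and $P_+$ the subalgebra generated by those of positive weight. It suffices to show that $P_-+P_+$ is stable under bracketing with a low bracket $v$. This is clear for $[v,P_-]$, which is spanned by low brackets, and for $[v,P_+]$ if $v$ has positive weight. The remaining case follows by induction on the length from $[v,[p,p']]=[[v,p],p']+[p,[v,p']]$, where $p$ is a generator of $P_+$, so that $[v,p]$ is low.

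Thus a bracket of weight $\leq0$ with non-zero initial form contains fewer than $2^M$ new members.

\emph{Step 3: lowering $c$.} Consider the system of initial forms, and give the new members weight $-c+\varepsilon$, where $0<\varepsilon<2^{-M}/N$ is rational. Take a non-vanishing bracket of degree $d$ with $j$ new members. Either $d=0$ and $j=0$, or $d\leq-1/N$ and $j<2^M$. So its weight $d+j\varepsilon$ is not positive. The values of these brackets span $T$, since the filtration is maximal.

Lemma \ref{priv} now gives admissible coordinates for this system. They are built by \eqref{exp} from homogeneous brackets. Hence they are homogeneous, of degrees $u_i$ after reordering, and their new weights lie between $u_i-2^M\varepsilon$ and $u_i$.

The remaining terms of a member of weight $a$ have degree $d\geq a+1/N$, and total degree in $x$ at most $N(d+c)$. Their new weight is at least $d-2^M\varepsilon N(d+c)$. For small $\varepsilon$ this is $\geq a+\varepsilon$ for all such $d$. So $\cS_{c-\varepsilon}$ is nilpotent, a contradiction.
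\end{proof}

\section{Maximal contact}
\subsection{The coefficient system}
Let $\cT$ be a non-trivial system. Let $Z$ be as in \eqref{exp}, with $r\geq1$ and with transversal vector fields $\theta_i\in L^{-u_i}$, where $u_i\geq0$. Identify $R$ with $\cO_Z[[\tau]]$ and expand each member of weight $a$ as
$$\sum_\alpha\tau^\alpha f_\alpha\qquad\text{or}\qquad\sum_\alpha\tau^\alpha\Bigl(\eta_\alpha+\sum_if_{\alpha i}\frac\partial{\partial\tau_i}\Bigr),$$
where $f_\alpha,f_{\alpha i}\in\cO_Z$ and $\eta_\alpha\in D_Z$. Give weight $a-\langle u,\alpha\rangle$ to $f_\alpha$ and $\eta_\alpha$, and weight $a+u_i-\langle u,\alpha\rangle$ to $f_{\alpha i}$.

These weights lie in $\Gamma$ and are bounded above. By noetherianity there is a finite subfamily $\cT_Z$ such that each coefficient is an $\cO_Z$-combination of members of $\cT_Z$ of at least its own weight. This property persists under admissible moves.

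Weights $w$ on $Z$ are $\delta$-admissible for $\cT_Z$ exactly when $(\delta u,w)$ is $\delta$-admissible for $\cT$. So admissible moves on $Z$ \emph{lift} to $R$. We say that B \emph{stays on $Z$} if the $\tau$-components of the answer are zero; the answer is then also an answer on $Z$. If $\cT_Z$ is trivial, then $u\neq0$ and $(Nu,0)$ is an admissible move in which B cannot stay on $Z$.

\begin{lemma}\label{rest}
Suppose that finitely many admissible moves for $\cT_Z$ have been lifted, and that B has stayed on $Z$. Let $\cT'$ and $\cT'_Z$ be the transforms, on $R'$ and $Z'$.
\begin{enumerate}
\item Admissible moves for $\cT'_Z$ lift to admissible moves for $\cT'$.
\item Suppose that $\cT'$ has an admissible filtration for which $Z'$ is defined by $r$ adapted coordinates of weights $u_1,\ldots,u_r$. Then $\cT'_Z$ is nilpotent.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $R'=\cO_{Z'}[[\tau']]$ with $\tau_i=\mu^{u_i}\tau'_i$. The coefficients of $\cT'$ are the transforms of those of $\cT$, except that $u_i\tilde\eta_\alpha(\log\mu)$ is subtracted from the coefficient of $\tau'^\alpha\tau'_i\,\partial/\partial\tau'_i$. This coefficient has the same weight as $\eta_\alpha$, so the correction does not affect admissibility. This proves (1).

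The $\tilde\theta_i$ satisfy \eqref{char} with respect to $\tau'$. Indeed, this is clear after inverting the equation of $E'$, which is not a zero divisor modulo $(\tau'_1,\ldots,\tau'_{i-1})$. So the identification $R'=\cO_{Z'}[[\tau']]$ is given by \eqref{exp} for the $\tilde\theta_i$.

Let $F$ be the filtration in (2). Let $\tilde F$ be obtained from its restriction to $Z'$ by giving weight $u_i$ to $\tau'_i$. Since $\tilde\theta_i$ has weight $\geq-u_i$ for $F$, formula \eqref{exp} gives $F^a\subset\tilde F^a$. The two filtrations have the same weights, so they are equal by Lemma \ref{same}. Hence the restriction of $F$ is admissible for $\cT'_Z$.
\end{proof}

\subsection{Center manifolds}
Let $h$ be a vanishing elementary vector field. Its \emph{center manifold} $Z$ is defined by the ideal $I$ generated by the $R_\lambda$, $\lambda\neq0$. By Lemma \ref{eigen}, any filtration for which $h$ has weight $\geq0$ has adapted coordinates in which $I=(t_1,\ldots,t_r)$, the $t_i$ being those $x_i$ with non-zero eigenvalue.

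\begin{lemma}\label{center}
Consider a move for which $h$ has weight $\geq0$, and assume that $h$ still vanishes in $R'$. Then the strict transform $Z'$ passes through the new origin. Either $Z'$ is the center manifold of $h$ in $R'$, or the new center manifold has codimension greater than $r$.
\end{lemma}
\begin{proof}
The ideal $I'$ of $Z'$ is generated by the $\sigma^{-a}(I\cap F^a)$, and so by the $t'_i=t_i/\sigma^{w_i}$, where $w_i$ is the weight of $t_i$. It is stable under $h$. Since $t_i$ has non-zero eigenvalue, $t_i=h(f_i)$ for some $f_i\in I\cap F^{w_i}$. Put $f'_i=f_i/\sigma^{w_i}\in I'$. Then
$$t'_i=h(f'_i)+w_i\,h(\log\sigma)f'_i.$$
As $h$ vanishes, $t'_i\in\m'$, and $h$ is bijective on $I'/\m'I'$. So $I'$ is generated by elements of the $R'_\lambda$, $\lambda\neq0$. Thus $Z'$, which is non-singular of codimension $r$, contains the new center manifold.
\end{proof}

\section{End of the proof of Proposition \ref{p1}}
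We use induction on $n$. For $n=0$ a non-trivial system is not nilpotent. Let $\cS$ be nilpotent and put $c=c(\cS)$. It suffices to reach a transform $\cS'$ such that $(\cS')_c$ is not nilpotent. Indeed, then either $\cS'$ is not nilpotent or $c(\cS')>c$, and Lemma \ref{crit} bounds the repetitions. Player A stops as soon as this goal is reached.

\subsection{The monomial case $c=0$}
For a member $(\theta,a)$ with $a>0$, let $I_\theta$ be the smallest $D$-stable ideal containing its coefficients. The $D$-stable ideals are exactly those generated by monomials. Choose $d>0$ with all the $d/a$ integral, and put $I=\sum I_\theta^{d/a}\neq0$.

Combinatorial blow-ups are admissible with $\delta=0$. They satisfy $D'=R'D$, so they transform $I$ into $IR'$. Thus A can reach $I=(s^\alpha)$. If $\alpha_j>0$, the move with weight $d\delta/\alpha_j$ on $s_j$ alone is $\delta$-admissible for sufficiently divisible $\delta>0$, and it removes this factor from $I$. So A reaches $I=R$. Then some member of positive weight is non-zero modulo $(s)$, and $(\cS')_0$ is not nilpotent.

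\subsection{The case $c>0$}
We work with systems $\cT$ consisting of the current transform of $\cS$ and of vector fields of weight $-c$. Initially $\cT=\cS_c$. Until the goal is reached, every such system is nilpotent. To \emph{play along $Z$} means to lift the strategy for $\cT_Z$ given by the induction hypothesis or, if $\cT_Z$ is trivial, to make the move $(Nu,0)$. By Lemma \ref{wit} there are two cases.

\emph{First case: $\cT$ has a contact pair $(\theta,g)$ of weight $b$.} Player A plays along $Z=\{g=0\}$, with $u_1=b$. If B does not stay on $Z$, then $b>0$ and $\tilde g\in L'^b$ is a unit, so the goal is reached. Otherwise $(\tilde\theta,\tilde g)$ is again a contact pair and $\tilde g$ defines $Z'$.

Take any admissible filtration for $\cT'$. For some adapted coordinate $x_i$, both $\tilde\theta(x_i)$ and $\partial\tilde g/\partial x_i$ are units. These two facts give $w(x_i)\leq b$ and $w(x_i)\geq b$. By Lemma \ref{same}, we can replace $x_i$ by $\tilde g$. Lemma \ref{rest} shows that $\cT'_Z$ is nilpotent. This cannot last indefinitely, so the goal is reached.

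\emph{Second case: there is $h$ as in \eqref{h}.} We proceed by rounds. At the start of a round, $\cT$ contains a basis of $D$, and $h\in L^0$ is vanishing and elementary. Take a maximal filtration for $\cT$. The center manifold $Z$ of $h$ is defined by $r$ adapted coordinates, of weights $u_1,\ldots,u_r\in\Gamma$. Lemma \ref{priv} provides transversal fields $\theta_i\in L^{-u_i}$, and A plays along $Z$.

After each move, let $\cT^+$ be $\cT'$ together with a basis of $D'$ of weight $-c$. Suppose first that $h$ no longer vanishes. Apply \eqref{br} to \eqref{h}. Each correction term is zero or has a factor of positive weight, so it vanishes. Hence some $[\tilde\theta_\iota,\tilde\theta'_\iota]$ does not vanish. By Lemma \ref{pair} we are in the first case.

Suppose now that $h$ still vanishes. By Lemma \ref{center}, B has stayed on $Z$. If the center manifold has codimension greater than $r$, we start a new round with $\cT^+$. Otherwise it is $Z'$. For a maximal filtration of $\cT^+$, it is defined by adapted coordinates $t_j$ of weights $u^+_j$.

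The matrix $(\tilde\theta_it_j)$ is invertible, and an entry can be a unit only if $u_j^+\leq u_i$. So $u^+_i\leq u_i$ for all $i$, after reordering. If one of these inequalities is strict, we start a new round with $\cT^+$. If not, $\cT'_Z$ is nilpotent by Lemma \ref{rest}, and A continues the round with $\cT'$.

Each round is therefore finite. From one round to the next, either $r\leq n$ increases, or $r$ is unchanged and $\sum u_i\in\Gamma_{\geq0}$ decreases. So there are finitely many rounds, and Proposition \ref{p1} is proved. \qed

\part{Integrable forms}

\section{Lifting transformations from a quotient}
Let $Q$ and $R$ be models. A local homomorphism $Q\to R$ is \emph{log smooth} if it sends monomials to monomials, and a basis of $\Omega_Q$ to part of a basis of $\Omega$. It is then injective, since its Jacobian matrix has maximal rank.

\begin{lemma}\label{lift}
Let $Q\to R$ be log smooth, and consider a move of A on $Q$. Playing on $R$, A can reach a model $R'$ with a compatible log smooth homomorphism $Q'\to R'$, for some answer $Q'$. Forms that complete a basis of $\Omega_Q$ to a basis of $\Omega$ also complete a basis of $\Omega_{Q'}$ to a basis of $\Omega'$.
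\end{lemma}
\begin{proof}
Let $(\bar s,\bar x)$ and $w$ be the move. By log smoothness, the $\bar x_i$ can be taken among the coordinates $x$ of $R$. By ramifications and combinatorial blow-ups, A arranges that the $\bar s_j^{1/w(\bar s_j)}$ with $w(\bar s_j)>0$ are monomials of $R$, and that one of them, say $\mu$, divides the others. These moves preserve our hypotheses.

Put $w_i=w(\bar x_i)$. We maintain a monomial $\rho$ dividing $\mu$, initially $1$, such that the $\bar x_i/\rho^{w_i}$ are among the coordinates $x$. If $\mu/\rho$ is a unit, we stop. Otherwise A gives weight one to an $s_j$ dividing $\mu/\rho$, weight $w_i$ to $\bar x_i/\rho^{w_i}$, and weight zero to the other coordinates. Then $\rho$ is replaced by $\rho\sigma$. If some $\bar x_i/\rho^{w_i}$ is now a unit, we stop. If not, the degree of $\mu/\rho$ has dropped by one, and we repeat. When all $w(\bar s_j)$ are zero, the single move with weights $w_i$ on the $\bar x_i$ suffices.

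At the end, (U) gives $Q'\to R'$, and it sends monomials to monomials. By \eqref{basis} and induction on the number of moves, $\Omega'$ is generated by $\Omega$ and the $\rho^{-w_i}d\bar x_i$. So it is generated by $\Omega$ and $\Omega_{Q'}$. Counting generators gives the assertions.
\end{proof}

\section{Quotient by an elementary vector field}
Let $\cF^\perp\subset K\otimes\Omega$ be the annihilator of $\cF$. A form $\beta\in K\otimes\Omega$ is \emph{closed along $\cF$} if $d\beta$ is zero on $\cF\times\cF$. The following proposition is what the induction requires.

\begin{proposition}\label{p2}
Let $\cF$ be a foliation on a model, and consider finitely many forms $\beta$ closed along $\cF$. Player A can reach a model in which:
\begin{enumerate}
\item $\cF$ is in integrable form.
\item Each $\beta$ coincides on $\cF$ with $d(g+\sum_{j\in J}\lambda_jY_j)$, where $g,\lambda_j\in R[1/E]$ and the $\lambda_j$ are first integrals.
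\item If $\cF$ has rank one, a generator $\xi$ given in advance is a Laurent monomial times a non-vanishing element of $D$.
\end{enumerate}
\end{proposition}

This implies Theorem \ref{t2}. It also implies Theorem \ref{t1}, with $J=\{p\}$. Indeed, for $i<p$ the first integral $H_i=Y_i-g_i$ shows inductively that $Y_i$ is a first integral.

\subsection{Construction of the quotient}
\begin{lemma}\label{quot}
Let $0\neq\xi\in\cF$. Player A can reach a model $R$ with a log smooth homomorphism $Q\to R$, where $\dim Q=l<n$, and with functions $Y_{l+1},\ldots,Y_n$ completing logarithmic coordinates of $Q$ to those of $R$, as follows. Let $K_Q$ be the fraction field of $Q$, and $V$ the $K_Q$-span of $\Omega_Q$ and $dY_{l+1},\ldots,dY_n$. Then:
\begin{enumerate}
\item $\cF^\perp$ is spanned by forms in $V$.
\item Each $\beta$ coincides on $\cF$ with $dg+\beta_0$, where $g\in R[1/E]$ and $\beta_0\in V$.
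\item $\xi$ is a Laurent monomial times a vector field $\eta$ with $\omega(\eta)\in K_Q$ for all $\omega\in V$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Corollary \ref{cor}, A first makes the denominators of the forms $\beta$ monomial, and then makes $\xi$ a Laurent monomial times an elementary $\eta\in D$. So the forms $\beta$ lie in some $\mathcal M=s^{-\alpha}\Omega$. The submodule $\mathcal N=\cF^\perp\cap\mathcal M$ is stable under the Lie derivative $\mathcal L_\eta$, because $\eta\in\cF$. It contains $i_\eta d\beta$, because $\beta$ is closed along $\cF$.

\emph{The non-singular case $\eta(\m)\not\subset\m$.} By \eqref{exp} we have $R=Q[[\tau]]$ and $\eta=\partial/\partial\tau$. Put $Y_n=\tau$. The operator $\sum_j(-\tau)^j\mathcal L_\eta^j/j!$ shows that the coefficients of the powers of $\tau$ in an element of $\mathcal N$ belong to $\mathcal N$. This gives (1). Let $g=\int_0^\tau\beta(\eta)\,d\tau$. Then $\mathcal L_\eta(\beta-dg)=i_\eta d\beta\in\mathcal N$. So $\beta-dg$ is congruent modulo $\mathcal N$ to its coefficient of $\tau^0$. This gives (2), and (3) is clear.

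\emph{The singular case.} By Lemma \ref{eigen}, with all weights zero, there are coordinates $z_i\in R_{\lambda_i}$ for $\eta$. The lattice
$$\Lambda=\{\alpha\in\ZZ^n;\ \textstyle\sum\alpha_i\lambda_i=0\}$$
is saturated and has rank $l<n$. The ring $R_0$ consists of the series with exponents in $\Lambda\cap\NN^n$. Let $C$ be the ring generated by $R_0$ and the $z^\alpha$, $\alpha\in\Lambda$. By Dickson's lemma, $C$ contains every element of $R[1/z_1\cdots z_n]$ whose exponents lie in $\Lambda$. In particular $\eta(z_i)/z_i\in C$.

The module $\mathcal N$ is generated by generalized eigenvectors of $\mathcal L_\eta$. Dividing each by a suitable $z^\alpha$, we see that $\cF^\perp$ is spanned by forms in $\sum_iC\,dz_i/z_i$.

Write $\beta=\beta_0+\beta_*$, where $\beta_0$ is the component of eigenvalue zero. Then $\beta_0\in\sum_iC\,dz_i/z_i$. There is $g\in R[1/E]$, with no component of eigenvalue zero, such that $\eta(g)=\beta_*(\eta)$. We get
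$$\mathcal L_\eta(\beta_*-dg)=(i_\eta d\beta)_*\in\mathcal N.$$
Since $\mathcal L_\eta$ is bijective on the parts of $\mathcal N$ and $\mathcal M$ with non-zero eigenvalues, $\beta_*-dg\in\mathcal N$.

It remains to find $Q$ with $C\subset K_Q$. Player A adds all the $z_i=0$ to $E$. Take a complete non-singular toric variety with character lattice $\Lambda$, such that each element of a finite generating set of $\Lambda\cap\NN^n$ has constant sign on each cone of its fan. By combinatorial blow-ups, A arranges that $z^\alpha$ or $z^{-\alpha}$ is regular, for each coordinate $z^\alpha$ of each maximal affine toric chart.

The order valuation of the new model $R'$ has its center in one of these charts, so the coordinates of that chart lie in $R'$. Let $Q$ be the completed local ring of the chart at the image of the origin, with its toric divisor. The forms $dz_i/z_i$ are still a basis of $\Omega'$, so $Q\to R'$ is log smooth.

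For each chosen generator $\alpha$ of $\Lambda\cap\NN^n$, either $z^\alpha$ or $z^{-\alpha}$ lies in $Q$. As $z^\alpha\in\m'$, it lies in the maximal ideal of $Q$. Hence $R_0\subset Q$ and $C\subset K_Q$. Finally, complete a basis of $\Lambda$ to a basis of $\ZZ^n$ by $\alpha_{l+1},\ldots,\alpha_n$, and put $Y_i=\log z^{\alpha_i}$.
\end{proof}

\subsection{End of the proof of Proposition \ref{p2}}
We use induction on $n$. If $\cF=0$, take the logarithmic coordinates $\log s_j,x_i$ and $J=\emptyset$. Otherwise apply Lemma \ref{quot}.

Let $\bar\cF$ be the annihilator, on $Q$, of $\cF^\perp\cap(K_Q\otimes\Omega_Q)$. By linear algebra over $K_Q$, the indices $l+1,\ldots,n$ split into sets $J_1$ and $I_1$, such that $\cF^\perp$ is spanned by $\bar\cF^\perp$ and forms
$$dY_i-\sum_{j\in J_1}c_{ij}\,dY_j-\gamma_i,\qquad i\in I_1,\quad c_{ij}\in K_Q,\quad\gamma_i\in K_Q\otimes\Omega_Q.$$
We renumber so that $J_1$ precedes $I_1$. Extend vector fields of $Q$ so that they kill $Y_{l+1},\ldots,Y_n$. Then $\cF$ is spanned by
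$$\hat\theta=\theta+\sum_{i\in I_1}\gamma_i(\theta)\frac\partial{\partial Y_i}\quad(\theta\in\bar\cF),\qquad\epsilon_j=\frac\partial{\partial Y_j}+\sum_{i\in I_1}c_{ij}\frac\partial{\partial Y_i}\quad(j\in J_1).$$
Since $[\hat\theta,\hat\theta']\in\cF$ projects to $[\theta,\theta']$, the space $\bar\cF$ is a foliation.

Each $dY_i$ with $i\in I_1$, and each $\beta_0$, coincides on $\cF$ with a form
$$\omega=\sum_{j\in J_1}b_j\,dY_j+\gamma,\qquad b_j\in K_Q,\quad\gamma\in K_Q\otimes\Omega_Q.$$
This form is closed along $\cF$. Now
$$d\omega(\hat\theta,\epsilon_j)=\theta(b_j),\qquad d\omega(\hat\theta,\hat\theta')=d\gamma(\theta,\theta').$$
So the $b_j$ are first integrals, and $\gamma$ is closed along $\bar\cF$.

Player A now plays on $Q$, lifting each move by Lemma \ref{lift}. First, the non-zero $b_j$ and the non-zero $\eta(Y_i)$, $i>l$, are made Laurent monomials. Then the induction hypothesis is applied to $\bar\cF$ and the forms $\gamma$. It gives logarithmic coordinates $Y_1,\ldots,Y_l$ of the final model $Q'$, and a set of indices $\bar J$. By Lemma \ref{lift}, $Y_1,\ldots,Y_n$ are logarithmic coordinates of the final model $R'$.

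Put $J=\bar J\cup J_1$. Each $\omega$ coincides on $\cF$ with
$$d\Bigl(\bar g+\sum_{j\in\bar J}\lambda_jY_j+\sum_{j\in J_1}b_jY_j\Bigr),$$
where $\bar g$, $\lambda_j$ and $b_j$ come from $Q'$ and have poles only along its divisor, and the $\lambda_j$ and $b_j$ are first integrals. Applied to $dY_i$, this gives the first integrals $H_i$ for $i\in I_1$. Together with those of $\bar\cF$, they prove (1). Applied to $\beta_0$, it proves (2).

In rank one, $\eta$ induces a vector field $\bar\eta$ that spans $\bar\cF$. If $\bar\eta\neq0$, we include property (3) for $\bar\eta$ in the induction. The coefficients $\eta(Y_1),\ldots,\eta(Y_n)$ then generate a fractional ideal generated by Laurent monomials. Combinatorial blow-ups make it principal. They preserve the logarithmic coordinates and properties (1) and (2). This gives (3). \qed

\part{Algebraic foliations}

\section{Birational models}
We prove Theorem \ref{t3}. All models are non-singular and obtained by blow-ups with non-singular centers. We use Hironaka's resolution and principalization of ideals \cite{Hir}. Assume that case (2) never occurs.

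Every $0\neq\hat f\in\widehat\cO_{M,P}$ then becomes, on a later model, a unit times a monomial in a regular system of parameters. Indeed, since $\hat f$ does not have infinite value, there are $N$ and $f\in\cO_{M,P}$ with $\hat f-f\in\m^N\widehat\cO_{M,P}$ and $\nu(f)<N\nu(\m)$. Make the ideals $(f)$, $\m$ and $(f)+\m^N$ principal and monomial. At the new center $\m^N\subset f\m'$, so $\hat f$ is a unit times $f$.

Consider the rings $S=\widehat\cO_{M,P}[z_1^{1/d},\ldots,z_n^{1/d}]$, where $z$ is a regular system of parameters. If the $z_i$ become units times monomials on a later model, then $S$ maps to a ring $S'$ of the same kind. By taking norms we see that finitely many non-zero elements of $S$ become units times monomials in some $S'$. Principalizing further and enlarging $d$, we can also arrange that prescribed roots of them exist and are totally ordered by divisibility.

Play the game of Proposition \ref{p2}, starting from the completed local ring of a first non-singular model. Let B maintain a local homomorphism from the current ring to a ring $S$. It is injective, since its Jacobian determinant is non-zero. By the previous paragraph and (U), B can maintain it after each move of A.

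When the game ends, one more enlargement of $S$ makes the equation of $E$ a unit times a monomial. We obtain $n-r$ independent first integrals
$$H=g+\sum_j\lambda_j\log z_j,\qquad g,\lambda_j\in S[1/z_1\cdots z_n],$$
in which the $\lambda_j$ are first integrals.

It remains to remove the roots. Decompose the coefficients under the Galois group $(\ZZ/d)^n$, so that $H=\sum_\chi H_\chi$. The group preserves $\cF$, so each $H_\chi$ is a first integral. If $H_\chi\neq0$, there is a non-zero first integral $\phi\in S[1/z_1\cdots z_n]$ of character $\chi$: take a coefficient of some $\log z_j$ in $H_\chi$, or $H_\chi$ itself if these are all zero. Then $\phi^d$ and $\phi^{d-1}H_\chi$ are first integrals of the form required in (1). The $dH$ are combinations of their differentials, so $n-r$ of them are independent. \qed

\section{The obstruction to globalization}
We prove Theorem \ref{t4}.

\subsection{The resonant points}
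At the point $(0,0,-p)$, where $p\geq1$ is an integer, $\xi$ has eigenvalues $1,-p,0$. Take generalized eigenfunctions $x$, $\tilde y$ and $\zeta$, where $\tilde y$ is a unit times $y$ and $\zeta\equiv z+p$ modulo $y$. Then $R_0=k[[u,\zeta]]$, with $u=x^p\tilde y$.

Write $\zeta\equiv z+p+y\,a(x,z)$ modulo $y^2$. Then
$$\xi(\zeta)\equiv y\bigl((1-x)^{-1}+(x\partial_x+z)a\bigr)\pmod{y^2}.$$
At $z=-p$, the coefficient of $x^py$ is $1$. Hence $\xi(\zeta)=uv$ for a unit $v\in R_0$. Moreover $\xi(u)/u\equiv\zeta$ modulo $u$.

So $\xi$ acts on $R_0$ as $u\eta$, with $\eta$ non-singular. The field $\eta$ has a first integral $h$, with linear part $u$, whose restriction to $u=0$ has order two. In the coordinates $(h,\zeta)$ we have $\eta=v\partial_\zeta$. The series $u$ has two simple zeros $\zeta_\pm\in k[[h^{1/2}]]$, and the values of $v\partial_\zeta u$ at them have opposite leading terms.

\subsection{Points above them}
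Consider a valuation that is trivial on $k(z)$ and monomial in $x,y$, with rationally independent positive weights. The local ring of its center in $M$ is regular of dimension two and dominates $k[x,y,z]_{(x,y)}$. By the Zariski--Abhyankar factorization theorem \cite{Abh}, it is an iterated quadratic transform of that ring along the valuation. So it is the localization of a toric chart with coordinates $x',y',z$, where $x$ and $y$ are monomials in $x',y'$.

For all but finitely many $p$, the point $x'=y'=z+p=0$ of this chart is a point of $M$. Multiplying $x',y'$ by units, we may assume that $x$ and $\tilde y$ are monomials in them. The completed local ring is $R'=k[[x',y',\zeta]]$. Both $x'$ and $y'$ divide $u$ and have non-zero eigenvalue. Moreover $R'_0=R_0$, and each non-zero $R'_\lambda$ is a monomial in $x',y'$ times $R_0$.

Let $f_1/f_2$ be a non-zero meromorphic first integral, with $f_1,f_2$ coprime. Then $\xi f_1/f_1=\xi f_2/f_2$ lies in $R'$. We may multiply both by a unit so that $f_1\in R'_\lambda$. The common quotient then lies in $R_0$, and so $f_2\in R'_\lambda$ as well. It follows that the meromorphic first integrals form the field $k((h))$.

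Similarly, an invariant non-singular hypersurface has an equation in some $R'_\lambda$. An equation $f\in R_0$ of order one is excluded, since then $\xi f$ is a unit times $u$. So the only such hypersurfaces are $x'=0$ and $y'=0$.

Now let $H=g+\sum\lambda_j\log z_j$ be a first integral as in Theorem \ref{t3}(1). The $\lambda_j$ are first integrals, so they lie in $k((h))$. Suppose $z_j=0$ is not invariant. A pole of $g$ along it would give $\xi(g)$ a pole of order at least two, which the other terms cannot cancel. So $g$ has no pole there, and $\lambda_j=0$. Hence
$$H=g'+\alpha\log x+\beta\log u,\qquad\alpha,\beta\in k((h)),\quad g'\in R'[1/uh].$$

Take the component of eigenvalue zero in $\xi(H)=0$ and divide by $uv$. This gives $g_0\in R_0[1/uh]$ with
$$\frac\alpha{uv}+\beta\,\frac{\partial_\zeta u}u=-\partial_\zeta g_0.$$
The residues at $\zeta_\pm$ give $\alpha/(v\partial_\zeta u)(\zeta_\pm)+\beta=0$. The two denominators differ, so $\alpha=\beta=0$ and $H\in k((h))$. Thus there are no two independent first integrals of the required form. \qed

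\end{document}
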